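# Pfaffians in the cohomology of Siegel modular varieties and Galois representations for even orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buzzard and Gee conjectured that an algebraic automorphic representation of an even special orthogonal group has a Galois representation whose Frobenius elements match its Satake parameters up to conjugacy in $\mathrm{SO}_{2n}$. The endoscopic classification only gives conjugacy in $\mathrm O_{2n}$, which leaves a sign undetermined at each prime. We determine these signs over $\mathbb Q$ for all automorphic representations of definite groups, and for all discrete automorphic representations of strongly regular weight in any signature. No condition is imposed on the level or the discriminant. The tools are Arthur's classification and Morel's stabilized fixed point formula for Siegel modular varieties, one term of which computes a Pfaffian.

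## Introduction

This article applies the stabilized fixed point formula of Morel [M] to a question that is not raised there. Let $V$ be a quadratic space of dimension $2n\ge4$ over $\mathbb Q$, and let $\pi$ be a discrete automorphic representation of $\mathrm{SO}(V)$ with integral infinitesimal character. At an unramified prime $p$, its Satake parameter $c_p(\pi)$ is an $\mathrm{SO}_{2n}$-conjugacy class in $\mathrm O_{2n}$. Buzzard and Gee [BG] predict that these classes are the Frobenius classes of a single Galois representation.

Transfer to $\mathrm{GL}_{2n}$ only remembers the characteristic polynomial of $c_p(\pi)$. It loses the sign of the Pfaffian $P(c_p(\pi))$, where $P(g)=\operatorname{Pf}(g-g^{-1})$.

We recover this sign from the Siegel modular variety of genus $n$. For $n$ even, $\mathrm{GSO}_{2n}$ is an endoscopic group of $\mathrm{GSp}_{2n}$. In the corresponding term of Morel's formula, the test functions at $p$ and at infinity are both odd under the outer automorphism. The two signs cancel, so this term survives, and at even powers of Frobenius it equals a multiple of the Pfaffian.

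Call $\pi$ *strongly regular* if its infinitesimal character is $(w_1,\dots,w_{n-1},\pm w_n)$, where the $w_i$ are integers, $w_n\ge1$ and $w_i-w_{i+1}\ge2$.

**Theorem.** *Let $\pi$ be a discrete automorphic representation of $\mathrm{SO}(V)$. Assume that*

*(a) $V$ is definite, or*

*(b) $\pi$ is strongly regular.*

*For every prime $\ell$ there is a continuous semisimple homomorphism*
$$\rho:\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\mathrm O_{2n}(\overline{\mathbb Q}_\ell)$$
*with the following property. If $p\ne\ell$ and $\pi$ is unramified at $p$, then $\rho$ is unramified at $p$, and the semisimple part of $\rho(\mathrm{Frob}_p)$ is conjugate to $c_p(\pi)$ under $\mathrm{SO}_{2n}$.*

The proof uses Arthur's classification [A3]. It therefore inherits the dependence of that book on the twisted weighted fundamental lemma, as do the earlier results quoted below. We prove nothing new at $\ell$ or at ramified primes. In indefinite signature, weights that are not strongly regular are only partly covered (Proposition 5.1.1).

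**Corollary.** *Let $\pi,\pi'$ be representations of $\mathrm{SO}(V)$ as in the theorem. Suppose that $c_p(\pi)$ and $c_p(\pi')$ have the same characteristic polynomial for a set of primes of density one. Then either these classes are equal at all primes where both are defined, or they are exchanged by the outer automorphism at all such primes.*

Let us compare the theorem with earlier work.

- Shin [Sh] constructed $\rho$ up to an outer automorphism at each prime, when the $\pm w_i$ are distinct.
- Kret and Shin [KS] removed this ambiguity for certain quasi-split groups over totally real fields, assuming a Steinberg component.
- Taïbi [T2] treated representations of level one of split groups of even rank. The idea of reading half-spin representations in the endoscopic part of Siegel modular varieties is taken from his paper.

The last two works also construct lifts to $\mathrm{GSpin}_{2n}$, which we do not. What is new here is the absence of any hypothesis at the finite places and, for definite groups, of any hypothesis at all.

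Section 1 contains recollections. Section 2 attaches to a generic parameter a family of $\mathrm{SO}_{2n}$-classes, compatibly with sums; this is close to [A3, §8.4], but we give a direct proof. Section 3 contains the local computations, and Section 4 extracts the Pfaffian from Morel's formula. Section 5 proves the theorem: first for weights with no small linear relation, then for definite groups by congruences, and finally in case (b). Two lemmas on Galois representations are deferred to the appendix.

Throughout, $\Gamma=\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. We fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and in each $\overline{\mathbb Q}_p$, lifts $\mathrm{Frob}_p\in\Gamma$ of geometric Frobenius, a prime $\ell$, and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Representations of $\Gamma$ are continuous and unramified almost everywhere.

## 1. Recollections

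### 1.1 Pfaffians

Let $\theta$ be the outer automorphism of an even special orthogonal group, or of its dual. We normalize $P$ so that, on the diagonal torus of $\mathrm{SO}_{2n}$,
$$P=\prod_i(x_i-x_i^{-1}),\qquad\text{and we put}\qquad Q=\prod_i(x_i+x_i^{-1}).$$
The function $Q$ is a polynomial in the coefficients of the characteristic polynomial. On $\mathrm O_{2n}$ we have
$$P(xgx^{-1})=\det(x)P(g),\qquad P(g\oplus g')=P(g)P(g').$$
Moreover, $P(g)=0$ if and only if $g$ has an eigenvalue $\pm1$; this holds in particular if $\det g=-1$. Two semisimple elements of $\mathrm O_{2n}$ are conjugate under $\mathrm{SO}_{2n}$ if and only if they have the same characteristic polynomial and the same value of $P$.

We map the $L$-group of $\mathrm{SO}(V)$ to $\mathrm O_{2n}$ in the usual way, so that the determinant is the discriminant character of $V$. The half-sum of the positive roots is integral, so Satake parameters need no twist.

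### 1.2 Parameters

By a *generic parameter* of rank $n$ we mean an isobaric sum $\varphi=\varphi_1\boxplus\dots\boxplus\varphi_k$ such that:

- the $\varphi_i$ are distinct self-dual cuspidal representations of $\mathrm{GL}_{2n_i}(\mathbb A)$ of orthogonal type, with $\sum n_i=n$;
- the infinitesimal character is $\{\pm w_1,\dots,\pm w_n\}$, for integers $w_1>\dots>w_n>0$, called the *weights*.

We say that $\varphi$ is *simple* if $k=1$. It is *spin-regular* if $\sum e_iw_i\ne0$ for every nonzero $e\in\{0,\pm1\}^n$. An *orientation* of $\varphi$ is one of the two infinitesimal characters $\zeta=(w_1,\dots,w_{n-1},\pm w_n)$.

Let $S(\varphi)$ be the set of ramified primes, and $\det\varphi$ the central character. The latter has sign $(-1)^n$ at infinity, and it determines a quasi-split form $G_\varphi$ of $\mathrm{SO}_{2n}$.

A generic parameter of rank one is called a *plane*. It comes from a character of the norm-one torus of an imaginary quadratic field. Allowing ramification at an auxiliary prime, we can find a plane with given field and weight whose character is trivial on the maximal compact subgroups at finitely many given primes.

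**Fact 1.2.1** ([CH], [BC], [Ca]). *The local components of a generic parameter $\varphi$ are tempered. There is a semisimple $r_\varphi:\Gamma\to\mathrm O_{2n}(\overline{\mathbb Q}_\ell)$, which is Hodge–Tate at $\ell$ with weights $\pm w_i$. For $p\notin S(\varphi)\cup\{\ell\}$, it is unramified at $p$, and $r_\varphi(\mathrm{Frob}_p)$ has the characteristic polynomial of the Satake parameter of $\varphi_p$.*

**Fact 1.2.2** ([A3, Theorems 1.5.1 and 1.5.2]).

*(i) A discrete automorphic representation of a quasi-split symplectic or even special orthogonal group has an isobaric transfer to the general linear group. The transfer is compatible with infinitesimal characters and with Satake parameters at all unramified primes. It is a sum of Speh representations $\tau[d]$, with $\tau$ self-dual and cuspidal.*

*(ii) Let $\varphi$ be generic. Each $\varphi_v$ has a finite packet of $\theta$-orbits of tempered representations of $G_\varphi(\mathbb Q_v)$, labelled injectively by characters of the component group of $\varphi_v$. One member has trivial label, and it is spherical if $\varphi_v$ is unramified.*

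*(iii) The discrete spectrum with transfer $\varphi$ consists of those products of members whose product of labels is trivial on the global component group $\{\pm1\}^k$. Each has total multiplicity $2$, counted over all its local $\theta$-conjugates.*

At infinity the packet consists of discrete series, and the component group is $\{\pm1\}^n$, with factors ordered by decreasing weight. By Shelstad's formulas [She], for each $i<n$ some member has label $s\mapsto s_is_{i+1}$.

**Fact 1.2.3** ([T1], [She]). *Let $V$ be positive definite, with $\mathrm{SO}(V)$ quasi-split at every prime. The description (iii) holds for $\mathrm{SO}(V)$, with the labels attached to this pure inner form. The label of the unique member at infinity takes the value $e(-1)^i$ on the $i$-th generator of $\{\pm1\}^n$, where the sign $e$ does not depend on the weights.*

### 1.3 The fixed point formula

Let $\mathbf G=\mathrm{GSp}_{2n}$ and $d=n(n+1)/2$, and let $\xi$ be an irreducible algebraic representation of $\mathbf G$. Write $IH^*$ for the intersection cohomology, with coefficients in $\xi$, of the minimal compactification of the Siegel variety of a neat level $K=K^p\mathbf G(\mathbb Z_p)$.

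Let $p\ne\ell$, and let $f^p$ be bi-invariant under $K^p$. By [M, Corollaire 5.3.3], for $j$ large,
$$\operatorname{Tr}(\mathrm{Frob}_p^j\times f^p\mid IH^*)=\sum_{\mathbf H}\iota(\mathbf G,\mathbf H)\,S^{\mathbf H}\big(f^{p,\mathbf H}f_p^{\mathbf H,j}f_\infty^{\mathbf H}\big).\tag{1}$$
The sum is over the split groups $\mathbf H=\mathrm G(\mathrm{Sp}_{2a}\times\mathrm{SO}_{2b})$ with $a+b=n$ and $b$ even. The function $f^{p,\mathbf H}$ is a transfer of $f^p$, and the other two factors are recalled in Section 3.

Morel writes the right side using Kottwitz's explicit distribution $ST^{\mathbf H}$. On functions that are stable cuspidal at infinity, this is Arthur's stable distribution $S^{\mathbf H}$. That identification is due to Kottwitz in unpublished work; see [Pe] for a published proof.

## 2. Endoscopy

### 2.1 The stable trace formula

Let $G$ be one of the groups above, and $\zeta$ a regular infinitesimal character. Let $T^G_\zeta$ be the trace on the part of the discrete spectrum with infinitesimal character $\zeta$. Arthur's stabilization ([A2], [A3, §3.3]) gives
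$$T^G_\zeta(f)=\sum_H\iota(G,H)\sum_{\zeta_H\mapsto\zeta}S^H_{\zeta_H}(f^H),\tag{2}$$
where $H$ runs over the elliptic endoscopic groups and the $S^H$ are stable. For quasi-split $G$, the term $H=G$ has coefficient $1$.

Fix a finite set $S$ of primes, and take $f=f_\infty f_Sh$ with $h$ spherical outside $S$. By the fundamental lemma and induction, each term of (2) is a finite linear combination of characters of $h$. These characters are families $c=(c_p)_{p\notin S}$ of Satake parameters. So (2) holds separately for the components $T_{\zeta,c}$ and $S_{\zeta,c}$.

Again by induction, a family that occurs in $S^H$ comes from a discrete automorphic representation of an iterated endoscopic group of $H$.

- The proper elliptic endoscopic groups of a form of $\mathrm{SO}_{2n}$ are products of two smaller quasi-split even orthogonal groups.
- The iterated endoscopic groups of $\mathrm{GSp}_{2n}$ are similitude groups $\mathrm G(L_1\times\dots\times L_r)$, with each $L_i$ symplectic or quasi-split even orthogonal. Their $L$-embeddings can be chosen to lift the standard ones; see [X].

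We may restrict automorphic forms to $\prod L_i$ and apply Fact 1.2.2(i). This shows that *the image of such a family in the dual of each classical factor of $H$ is the Satake family of an isobaric representation unramified outside $S$*. That representation is unique [JS], and we say that the family lies *above* it.

**Lemma 2.1.1.** *Let $\varphi$ be generic. A stable linear combination of the members of the packet of $\varphi_v$ is a multiple of their sum.*

*Proof.* At infinity this is Shelstad's description of the stable combinations of discrete series. Let $v$ be finite. The sums $\sum_\pi\langle x,\pi\rangle\pi$, with $x$ in the component group modulo the centre, form a basis of the span of the packet. The sum for $x=1$ is stable.

By [A3, Theorem 2.2.1], the sum for $x\ne1$ is induced from a Levi subgroup $L$. The inducing character is the transfer of a stable discrete character of a proper elliptic endoscopic group of $L$. Characters of this kind span a space that contains no nonzero stable character [A1, §6]. ∎

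### 2.2 Oriented Satake parameters

**Proposition 2.2.1.** *To each generic parameter $\varphi$ with orientation $\zeta$ one can attach classes $c_p(\varphi,\zeta)$, for $p\notin S(\varphi)$, with the following properties.*

*(i) $c_p(\varphi,\theta\zeta)=\theta c_p(\varphi,\zeta)$.*

*(ii) $c_p(\varphi\boxplus\varphi',\zeta\oplus\zeta')=c_p(\varphi,\zeta)\oplus c_p(\varphi',\zeta')$, whenever $\varphi\boxplus\varphi'$ is a generic parameter.*

*(iii) Let $G$ be an inner form of $G_\varphi$. Every family above $\varphi$ that occurs in $S^{G_\varphi}_\zeta$ or in $T^G_\zeta$ is equal to $(c_p(\varphi,\zeta))_{p\notin S}$.*

*Proof.* We use induction on the rank. Rank one is class field theory. By (2) and (ii), the assertion about $T^G$ follows from the assertions about the stable distributions. So we take $G=G_\varphi$.

*Suppose that $\varphi$ is simple.* No proper endoscopic group contributes above $\varphi$. Hence $T_{\zeta,c}=S_{\zeta,c}$ is stable for every family $c$ above $\varphi$.

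The global automorphism $\theta$ exchanges $\zeta$ and $\theta\zeta$, which are distinct. By Fact 1.2.2(iii), each product of members at $S\cup\{\infty\}$ therefore occurs exactly once with infinitesimal character $\zeta$. The families $c$ thus partition the product of the packets at $S\cup\{\infty\}$, and the sum over each part is stable.

By Lemma 2.1.1, applied at each place, exactly one part is nonempty. Taking $S=S(\varphi)$ defines $c(\varphi,\zeta)$. Uniqueness for every larger $S$ gives (iii), and applying $\theta$ gives (i).

*Suppose that $\varphi$ is not simple.* Orient its simple summands so that the sum of their orientations is $\zeta$, and define $c(\varphi,\zeta)$ as the sum of their families. Two choices differ by an even number of applications of $\theta$, so they give the same classes. Properties (i) and (ii) follow.

Let $c\ne c(\varphi,\zeta)$ be a family above $\varphi$. By induction it occurs in no proper endoscopic term, so $T_{\zeta,c}=S_{\zeta,c}$ is stable. Suppose that it is nonzero. By Lemma 2.1.1 at infinity, some fixed product of members at the finite places occurs together with *every* member at infinity.

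Choose $i$ such that $w_i$ and $w_{i+1}$ belong to different simple summands. The trivial label and the label $s\mapsto s_is_{i+1}$ have different restrictions to $\{\pm1\}^k$. This contradicts Fact 1.2.2(iii). ∎

**Corollary 2.2.2.** *Let $\pi$ be a strongly regular discrete automorphic representation of $\mathrm{SO}(V)$, with infinitesimal character $\zeta$. There is a generic parameter $\varphi$ such that, whenever $\pi$ is unramified at $p$, we have $p\notin S(\varphi)$ and $c_p(\pi)=c_p(\varphi,\zeta)$.*

*Proof.* The family of $\pi$ occurs in $T_\zeta$. By (2), it lies above a sum of representations $\tau[d]$, with infinitesimal character $\{\pm w_i\}$. No two of these integers differ by $1$, so every $d$ equals $1$. None of them is zero, so every summand has even dimension. The sum is therefore a generic parameter, and Proposition 2.2.1 applies. ∎

## 3. Local computations

In this section $n$ is even, and $\mathbf H_0=\mathrm{GSO}_{2n}$ is the term $b=n$ of (1). Let $\nu$ be the character of the dual groups that records the central character. We use even powers of Frobenius, because their test functions only involve $\nu$ and the orthogonal part of the Satake parameter.

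**Lemma 3.1.** *Let $t$ be a Satake parameter, with image $\bar t$ in the special orthogonal group. The Satake transform of $f_p^{\mathbf H,2j}$ at $t$ is*
$$p^{jd}\nu(t)^{-j}Q(\bar t^{\,j})\quad\text{if }\mathbf H=\mathbf G,\qquad\qquad p^{jd}\nu(t)^{-j}P(\bar t^{\,j})\quad\text{if }\mathbf H=\mathbf H_0.$$

*Proof.* By the proof of [M, Proposition 4.1], normalized as in [M, §6], the transform is
$$p^{jd}X^{-2j}\prod_i(1\pm X_i^{2j}).$$
The sign is $+$ for $\mathbf G$ and $-$ for $\mathbf H_0$. In these coordinates $\nu=X^2\prod_iX_i^{-1}$. Factor $X_i^j$ out of the $i$-th term, and use that $n$ is even. ∎

**Lemma 3.2.** *Suppose that the restriction of $\xi$ to $\mathrm{Sp}_{2n}$ has infinitesimal character $(w_1,\dots,w_n)$. Then*
$$f_\infty^{\mathbf H_0}=\pm(f_\zeta-f_{\theta\zeta}),$$
*where $f_\zeta$ is the average of the pseudo-coefficients of a discrete series packet whose infinitesimal character on $\mathrm{SO}_{2n}$ is $\zeta=(w_1,\dots,w_n)$.*

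*Proof.* Use the definition in [M, §5.3]. By [M, Exemple 3.2.4], the set $\Omega_*$ has two elements: the identity, and the change of sign of the last coordinate. Their determinants are $1$ and $-1$. ∎

At the ramified primes we only need a nonvanishing statement.

**Lemma 3.3.** *Let $\Pi$ be a nonzero representation of finite length of $\prod_{v\in S}\mathbf H_0(\mathbb Q_v)$ whose character is stable. There is a function $f_S$ on $\prod_{v\in S}\mathbf G(\mathbb Q_v)$ such that $\operatorname{tr}\Pi(f_S^{\mathbf H_0})\ne0$.*

*Proof.* The Weyl group of $\mathbf G$ is generated by that of $\mathbf H_0$ and by $\theta$. So the stable classes of $\mathbf H_0(\mathbb Q_v)$ over a strongly regular class of $\mathbf G(\mathbb Q_v)$, when there are any, form one $\theta$-orbit.

The transfer factor is invariant under $\theta$. Indeed, $\mathbf G$ is split, the $L$-embedding is trivial on the Weil group, and $\theta$ is induced by an element of $\widehat{\mathbf G}$ that multiplies the endoscopic element by a central one. None of the factors of [LSh] changes.

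By the Weyl integration formula, $f_S\mapsto\operatorname{tr}\Pi(f_S^{\mathbf H_0})$ is therefore given on regular elements by a nowhere vanishing factor times the sum of the characters of the local $\theta$-conjugates of $\Pi$.

This sum is the character of a nonzero representation. By Harish-Chandra's theorem, it is nonzero at some strongly $\mathbf G$-regular element. That element has an image in $\mathbf G$, because $\mathbf G$ is split. Take for $f_S$ the characteristic function of a small neighbourhood of the image. ∎

## 4. The Pfaffian term

Let $S$ be a finite set of primes containing $\ell$. A function $a(p,j)$, defined for $p\notin S$ and $j\ge1$, is *of Galois type* if
$$a(p,j)=F(\mathrm{Frob}_p^j),$$
where $F$ is a linear combination of characters of finite-dimensional $\ell$-adic representations of $\Gamma$. These functions form an algebra.

**Theorem 4.1.** *Let $\varphi$ be a generic parameter with $\det\varphi=1$, and let $S=S(\varphi)\cup\{\ell\}$. Then $(p,j)\mapsto P(c_p(\varphi,\zeta)^j)$ is of Galois type.*

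*Proof.* Write $c_p=c_p(\varphi,\zeta)$. If $\varphi$ is a sum of two generic parameters of determinant $1$, we conclude by induction and Proposition 2.2.1(ii). So we assume:

$(*)$ no proper nonempty subsum of $\varphi$ has determinant $1$.

The rank $n$ is even. Choose $\xi$ as in Lemma 3.2.

*Representations of $\mathbf H_0$.* By Fact 1.2.2, the split group $\mathrm{SO}_{2n}$ has a discrete automorphic representation above $\varphi$ that is spherical outside $S$. It is tempered at infinity, hence cuspidal. It extends to a cuspidal representation of $\mathbf H_0$ [LS].

We twist this extension by a character of the similitude factor. The restrictions of a Hecke character of $\mathbb Q$ to finitely many groups $\mathbb Z_p^\times$ and to $\mathbb R_{>0}$ can be prescribed freely. So we may assume that the extension is spherical outside $S$, and that its component at infinity lies in one of the two packets of Lemma 3.2. Its central character $\omega$ is then algebraic.

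Consider all discrete automorphic representations $\tilde\pi$ of $\mathbf H_0$ that lie above $\varphi$, are spherical outside $S$, have central character $\omega$, and belong at infinity to one of these two packets. Put
$$\Pi=\bigoplus_{\tilde\pi}m(\tilde\pi)\,\tilde\pi_S\ne0.$$

For $v\in S$, the representation $\tilde\pi_v$ has a fixed central character and contains a member of the finite packet of $\varphi_v$. This leaves finitely many possibilities. Each occurs with finite multiplicity, so $\Pi$ has finite length.

The group $\mathbf H_0$ is split with connected centre. Its proper elliptic endoscopic groups are therefore split groups $\mathrm G(\mathrm{SO}_{2a}\times\mathrm{SO}_{2b})$. By $(*)$, they contribute nothing above $\varphi$. Thus $S^{\mathbf H_0}=T^{\mathbf H_0}$ above $\varphi$, and the character of $\Pi$ is stable. Fix $f_S$ as in Lemma 3.3, and a neat level under which it is bi-invariant.

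*A projector.* Consider the subalgebra of the spherical Hecke algebra of $\mathbf G$ outside $S$ generated, at the various primes, by $\nu^{\pm1}$ and by the coefficients of the characteristic polynomial in dimension $2n+1$.

With $f_S$ and $\xi$ fixed, only finitely many characters of this algebra occur on the right side of (1). Each is given by an isobaric representation of $\mathrm{GL}_{2n+1}$ and a Hecke character, both unramified outside $S$. Two distinct such pairs differ at infinitely many primes [JS].

Given a prime $p_0\notin S$, we can therefore find an element $h$ of this algebra that involves only a finite set $S_h$ of primes with $p_0\notin S_h$, takes the value $1$ on $(\varphi\boxplus1,\omega)$, and vanishes on the other pairs.

*The terms of (1).* Apply (1) to $f_Sh$ and $\mathrm{Frob}_p^{2j}$, for $p\notin S\cup S_h$.

If $0<b<n$, a family that survives $h$ would exhibit a subsum of $\varphi\boxplus1$ of dimension $2b$ and determinant $1$. Having even dimension, this would be a subsum of $\varphi$. So these terms vanish by $(*)$.

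By Lemma 3.1, the term $\mathbf H=\mathbf G$ is $A\,(p^d\omega(p)^{-1})^jQ(c_p^j)$, where $A$ does not depend on $p$, $j$ or $h$.

The term $\mathbf H_0$ is a sum over the representations $\tilde\pi$ above. Restrict their automorphic forms to $\mathrm{SO}_{2n}$ and apply Proposition 2.2.1. The image of the Satake parameter of $\tilde\pi_p$ is $c_p$ if the infinitesimal character is $\zeta$, and $\theta c_p$ if it is $\theta\zeta$. In the second case the Pfaffian changes sign, and so does the trace at infinity, by Lemma 3.2. The two kinds of contributions therefore add. For $j$ large we obtain
$$\operatorname{Tr}(\mathrm{Frob}_p^{2j}\times f_Sh\mid IH^*)=(p^d\omega(p)^{-1})^j\big(A\,Q(c_p^j)+B\,P(c_p^j)\big),\tag{3}$$
where $B$ is a nonzero constant times $\operatorname{tr}\Pi(f_S^{\mathbf H_0})$. Thus $B\ne0$.

*Conclusion.* For fixed $p$, both sides of (3) are linear combinations of functions $j\mapsto\lambda^j$ with $\lambda\ne0$. So (3) holds for all $j\ge1$.

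The Hecke operator commutes with $\Gamma$, and $g\mapsto\operatorname{tr}\sigma(g^2)$ is a virtual character for every representation $\sigma$. Hence the left side of (3) is of Galois type. So are $(p^d\omega(p)^{-1})^j$, its inverse, and $Q(c_p^j)=Q(r_\varphi(\mathrm{Frob}_p^j))$.

This gives a combination of characters $F_h$ with $F_h(\mathrm{Frob}_p^j)=P(c_p^j)$ for all $p\notin S\cup S_h$. By Chebotarev's theorem, $F_h$ does not depend on $h$. Since $p_0$ was arbitrary, the equality holds for all $p\notin S$. ∎

## 5. Applications

Let $\varphi$ be generic, and let $p\notin S(\varphi)\cup\{\ell\}$. By Fact 1.2.1,
$$P(c_p(\varphi,\zeta))=\varepsilon_p\,P(r_\varphi(\mathrm{Frob}_p)),\qquad\varepsilon_p=\pm1.$$
The sign $\varepsilon_p$ is determined whenever the two sides are nonzero. We call such primes *significant*. They satisfy $\det\varphi(p)=1$.

We say that $\varphi$ is *coherent* if $\varepsilon_p$ has the same value at all significant primes. In that case, by §1.1, one of $r_\varphi$ and $\theta r_\varphi$ has Frobenius classes $c_p(\varphi,\zeta)$ for all $p\notin S(\varphi)\cup\{\ell\}$.

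Planes are coherent, by class field theory. A prime other than $\ell$ at which a plane is split and unramified is significant for it. Indeed, the Frobenius eigenvalues are not roots of unity, because the weight is nonzero. Proposition 2.2.1(ii) now gives two rules.

- A generic parameter whose simple summands are coherent is coherent.
- Let $p,q$ be significant for $\varphi$. Let $\eta$ be a sum of planes that are split and unramified at $p$ and $q$, with $\varphi\boxplus\eta$ generic. If $\varepsilon_p=\varepsilon_q$ for $\varphi\boxplus\eta$, then $\varepsilon_p=\varepsilon_q$ for $\varphi$.

### 5.1 Spin-regular parameters

**Proposition 5.1.1.** *Every spin-regular generic parameter is coherent.*

*Proof.* If $\det\varphi=1$, combine Theorem 4.1 with Lemma 6.1.

Otherwise, let $E$ be the quadratic field of $\det\varphi$, and let $p,q$ be significant. They split in $E$.

- If $E$ is imaginary, let $\eta$ be a plane with field $E$.
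- If $E$ is real, choose an imaginary quadratic field $E_1$ in which $p$ and $q$ split. Let $E_2$ be the third quadratic subfield of $EE_1$. Let $\eta$ be the sum of two planes with fields $E_1$ and $E_2$.

Choose each plane unramified at $p$ and $q$, with weight larger than the sum of all the weights already present. Then $\varphi\boxplus\eta$ is spin-regular and has determinant $1$. It is coherent by the first case, and the second rule gives $\varepsilon_p=\varepsilon_q$. ∎

### 5.2 Definite groups

*Proof of the theorem in case (a).* The argument is the method of congruences of Wiles and Taylor [Ta], with the Pfaffian carried along.

Let $G=\mathrm{SO}(V)$, and let $S$ consist of $\ell$ and the primes where $\pi$ is ramified. Choose a level $K^\ell$, hyperspecial outside $S$, under which $\pi$ has a fixed vector. Put
$$Y=G(\mathbb Q)\backslash G(\mathbb A_f)/K^\ell.$$

Let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbb Q_\ell$, and $\mathcal H$ the spherical Hecke algebra outside $S$ over $\mathcal O$. For each $p\notin S$, the functions $\operatorname{tr}(c_p^j)$ and $P(c_p)$ are Satake transforms of elements of $\mathcal H$.

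For an algebraic representation $\xi$ with lattice $\Lambda_\xi$, and a small compact open subgroup $U\subset G(\mathbb Q_\ell)$, let $M(\xi,U)$ be the module of $U$-equivariant maps $Y\to\Lambda_\xi$. The eigenvalues of $\pi$ define a character $\lambda:\mathcal H\to\mathcal O$. For a suitable $\xi$, it occurs in $M(\xi,U)$ for all small $U$.

Let $\xi_0$ have infinitesimal character $(3^{n-1},\dots,3,1)$. These weights are strongly regular and spin-regular. Given $m\ge1$, choose $U$ so small that it acts freely on $Y$, and trivially modulo $\ell^m$ on both lattices. Then $M(\xi,U)/\ell^m$ and $M(\xi_0,U)/\ell^m$ are both direct sums of copies of the Hecke module $C(Y/U,\mathcal O/\ell^m)$.

It follows that $\lambda\bmod\ell^m$ factors through the image $R$ of $\mathcal H$ in $\operatorname{End}M(\xi_0,U)$.

The action of $\mathcal H$ is semisimple after inverting $\ell$. So the systems of eigenvalues embed $R$ as a compact subring of $\prod_i\overline{\mathbb Q}_\ell$. By Corollary 2.2.2 and Proposition 5.1.1, the $i$-th system has a representation $\rho_i$ as in the theorem, unramified outside $S$.

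The tuples $(\operatorname{tr}\rho_i(g))_i$ and $(P(\rho_i(g)))_i$ lie in $R$ when $g$ is conjugate to some $\mathrm{Frob}_p$ with $p\notin S$. By Chebotarev's theorem, they lie in $R$ for all $g$. Applying $\lambda$ gives two continuous functions $\Gamma\to\mathcal O/\ell^m$. They are determined by their values on conjugates of Frobenius elements, so they are compatible as $m$ varies.

In the limit we obtain continuous functions $T,F:\Gamma\to\mathcal O$, unramified outside $S$, with
$$T(\mathrm{Frob}_p^j)=\operatorname{tr}(c_p(\pi)^j),\qquad F(\mathrm{Frob}_p)=P(c_p(\pi)).$$
Lemma 6.2 gives a semisimple $\rho$ with $\operatorname{tr}\rho=T$ and $P\circ\rho=F$. It is unramified outside $S$, and it has the required Frobenius classes by §1.1. ∎

### 5.3 Strongly regular representations

*Proof of the theorem in case (b).* By Corollary 2.2.2 and the first rule, it suffices to show that a simple generic parameter $\varphi$ of rank $n\ge2$ with $w_1-w_2\ge2$ is coherent. Let $p,q$ be significant. We will realize $\varphi$, or its sum with a plane, on a definite group.

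Let $\varphi'$ be a generic parameter of rank at least two whose determinant cuts out a quadratic field $E$, and let $v_0$ be a prime inert in $E$. There is a positive definite space $V'$ that agrees with the quasi-split space of $G_{\varphi'}$ at every prime except possibly $v_0$. Indeed, the discriminant has the correct sign, and the Hasse invariant at $v_0$ can be chosen to satisfy the product formula. Since $v_0$ is inert, $\mathrm{SO}(V')$ is still quasi-split at $v_0$. So Fact 1.2.3 applies.

*Suppose that $\det\varphi\ne1$.* Take $\varphi'=\varphi$. The global component group is the centre, on which the product of the labels is automatically trivial. So $\mathrm{SO}(V')$ has an automorphic representation above $\varphi$, unramified at $p$ and $q$.

*Suppose that $\det\varphi=1$.* Choose an imaginary quadratic field $E$ in which $p$ and $q$ split, and a prime $v_0$ inert in $E$. Let $\eta_+$ and $\eta_-$ be planes with field $E$ and weights $w_1+1$ and $w_1-1$. Choose them unramified at $p$ and $q$, with trivial character at $v_0$. Both sums $\varphi\boxplus\eta_\pm$ are generic, since $w_1-1>w_2$.

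For the two parameters, choose the same member at $v_0$, and the members with trivial label at the other primes. The only condition for automorphy is that the product of the labels be trivial on the generator attached to the plane.

The weight of $\eta_+$ comes first in decreasing order, and that of $\eta_-$ comes second. By Fact 1.2.3, the two labels at infinity take opposite values on that generator. So one of the two parameters, which we call $\varphi'$, has an automorphic representation on $\mathrm{SO}(V')$ that is unramified at $p$ and $q$.

In both cases, Proposition 2.2.1 identifies the Satake parameters of this representation with $c(\varphi',\zeta')$, for some orientation $\zeta'$. The Galois representation given by case (a) has the same trace as $r_{\varphi'}$, so it is conjugate to $r_{\varphi'}$ under $\mathrm O_{2n'}$, where $n'$ is the rank of $\varphi'$. Hence $\varepsilon_p=\varepsilon_q$ for $\varphi'$, and by the second rule also for $\varphi$. ∎

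*Proof of the corollary.* The two Galois representations have the same trace and are semisimple, so they are conjugate under $\mathrm O_{2n}$. Hence $P(c_p(\pi))=\varepsilon P(c_p(\pi'))$ for all good $p\ne\ell$, with a single sign $\varepsilon$. Any two primes can be compared in this way, by choosing $\ell$ different from both. ∎

## 6. Appendix: two lemmas on Galois representations

**Lemma 6.1.** *Let $r:\Gamma\to\mathrm{SO}_{2n}(\overline{\mathbb Q}_\ell)$ be semisimple and Hodge–Tate at $\ell$, with spin-regular weights $\pm w_i$. Let $F$ be a linear combination of characters of $\Gamma$. Suppose that, for almost all $p$, there is a sign $e_p$ such that*
$$F(\mathrm{Frob}_p^j)=e_p\,P(r(\mathrm{Frob}_p^j))\qquad\text{for all }j\ge1.$$
*Then $F=P\circ r$ or $F=-P\circ r$.*

*Proof.* Let $M$ be the Zariski closure of the image of $\Gamma$ in the sum of $r$ and of semisimple representations affording $F$. Both $F$ and $P\circ r$ are regular class functions on $M$; we write $P$ for the second. Put
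$$Z^\pm=\{g\in M:F(g^j)=\pm P(g^j)\text{ for all }j\ge1\}.$$
These sets are closed, and by Chebotarev's theorem they cover $M$. So each connected component lies in one of them. Replacing $F$ by $-F$ if necessary, we assume that $M^\circ\subset Z^+$.

Let $C\subset Z^-$ be a component. It suffices to prove that $P$ vanishes on $C$. With $m=|M/M^\circ|$, we have $g^m\in M^\circ$ for $g\in C$. Hence
$$P(g^m)=0\qquad\text{for all }g\in C.\tag{4}$$

Suppose that $P(g)\ne0$ for some $g\in C$. We may take $g$ semisimple. It then normalizes a maximal torus $T$ of $M^\circ$ [St, Theorem 7.5].

By Sen's theorem [Se], $r(T)$ contains a conjugate of the Hodge–Tate cocharacter. The weights of $T$ in $r$ are therefore of the form $\pm\chi_1,\dots,\pm\chi_n$, and no nonempty signed sum of distinct $\chi_i$ is zero. In particular, the weight spaces are isotropic lines, and $g$ permutes them.

No cycle of this permutation contains two opposite weights. Such a cycle would have even length $2k$, and $g^k$ would exchange two dual isotropic lines. Then $g^{2k}$ would be the identity on these lines, and $g$ would have the eigenvalue $1$. This contradicts $P(g)\ne0$.

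So the sum $\chi$ of the weights in any cycle is a nontrivial character of $T$. For $t\in T$, the eigenvalues of $gt$ on a cycle of length $k$ are the $k$-th roots of $a\chi(t)$, where $a$ is a nonzero constant.

For general $t$, none of these eigenvalues is a $2m$-th root of unity. Then $P((gt)^m)\ne0$. Since $gt\in C$, this contradicts (4). ∎

**Lemma 6.2.** *Let $T,F:\Gamma\to\mathcal O$ be continuous, and let $\delta$ be a character of order at most two. Suppose that for every $m$ there exist:*

- *finitely many representations $\rho_i:\Gamma\to\mathrm O_{2n}(\overline{\mathbb Q}_\ell)$ of determinant $\delta$;*
- *a subalgebra $R\subset\prod_i\overline{\mathbb Q}_\ell$ containing all the tuples $(\operatorname{tr}\rho_i(g))_i$ and $(P(\rho_i(g)))_i$;*
- *a homomorphism $R\to\mathcal O/\ell^m$ sending these tuples to $T(g)$ and $F(g)$.*

*Then there is a continuous semisimple $\rho:\Gamma\to\mathrm O_{2n}(\overline{\mathbb Q}_\ell)$ with $\operatorname{tr}\rho=T$ and $P\circ\rho=F$.*

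*Proof.* Consider a polynomial identity over $\mathbb Q$, valid in $\mathrm O_{2n}$, among the values of $\operatorname{tr}$, $P$ and $\det$ on words. After clearing denominators, it holds for $(T,F,\delta)$ modulo every $\ell^m$. So it holds for $(T,F,\delta)$.

In particular, $T$ is a continuous pseudocharacter of dimension $2n$. It is the trace of a continuous semisimple representation $\rho$ [Ta].

Embed $\mathrm O_{2n}$ in $\mathrm{SO}_{2n+1}$ by $g\mapsto g\oplus\det g$. The conjugation invariants of tuples in $\mathrm{SO}_{2n+1}$ are generated by traces of words [Pr]. Hence $T+\delta$ defines an $\mathrm{SO}_{2n+1}$-pseudocharacter. By Lafforgue's theorem ([L, Proposition 11.7], [BHKT, Theorem 4.5]), $\rho\oplus\delta$ preserves a nondegenerate quadratic form.

Its $\delta$-isotypic part is nondegenerate, so it contains a nonisotropic stable line. The orthogonal complement of this line is isomorphic to $\rho$. We may thus take $\rho$ with values in $\mathrm O_{2n}$.

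Finally, $(g,h)\mapsto P(g)P(h)$ is invariant under simultaneous conjugation by $\mathrm O_{2n}$. By [Pr], it is a polynomial in traces of words in $g^{\pm1}$ and $h^{\pm1}$. Therefore
$$F(g)F(h)=P(\rho(g))\,P(\rho(h))\qquad\text{for all }g,h\in\Gamma.$$
This gives $F=\pm P\circ\rho$ with a single sign. If the sign is negative, replace $\rho$ by $\theta\rho$. ∎
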